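\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\numberwithin{equation}{section}

\title[Capillary hypersurfaces up to dimension seven]{Capillary hypersurfaces: finite index, stability and curvature estimates up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study properly embedded capillary hypersurfaces with no assumption on their area. We first show that, in a Euclidean half-space of any dimension and for any contact angle, such a hypersurface is a spherical cap if it has finite index and nonzero mean curvature. We then obtain curvature estimates for weakly stable capillary hypersurfaces in ambient dimension at most seven when the contact angle $\theta$ is close to $0$ or $\pi$. The constants do not depend on $\theta$, and near the boundary the estimate has the optimal order $\sin\theta$. It follows that, for these dimensions and angles, half-hyperplanes and spherical caps are the only weakly stable capillary hypersurfaces properly embedded in a half-space.
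\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold of dimension $n+1\ge3$ with smooth boundary. A two-sided hypersurface $\Sigma\subset M$ with $\partial\Sigma=\Sigma\cap\partial M$ is capillary if it has constant mean curvature $H$ and meets $\partial M$ at a constant angle $\theta\in(0,\pi)$. These hypersurfaces are the critical points, under a volume constraint, of the area minus $\cos\theta$ times the wetted area. We call $\Sigma$ weakly stable if the second variation is nonnegative on volume-preserving variations, and strongly stable if it is nonnegative on all variations.

Hong and Saturnino \cite{HS} proved that a noncompact weakly stable capillary surface in a half-space of $\R^3$ with $H\cos\theta\ge0$ is a half-plane. From this they deduced curvature estimates that do not depend on area. Related results were obtained by Li--Zhou--Zhu \cite{LZZ} and De Masi--De Philippis \cite{DD} for use in min-max theory. By analogy with hypersurfaces without boundary, one expects such theorems for $n\le6$. Our aim is to reach this range of dimensions, for properly embedded hypersurfaces, without assuming any growth of area.

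\subsection{Capillary hypersurfaces with finite index}
For $H\ne0$ the problem is the capillary form of do Carmo's question, which asks whether a noncompact constant mean curvature hypersurface with finite index must be minimal. For surfaces in a half-space of $\R^3$ this is proved in \cite{HS} when $H\cos\theta\ge0$. For properly embedded hypersurfaces without boundary it was proved by Ilias--Nelli--Soret \cite{INS} under a curvature bound, and recently in general by Niu \cite{Niu}. We treat all contact angles and all dimensions.

\begin{theorem}\label{thm:index}
Let $n\ge2$ and $\theta\in(0,\pi)$. Let $\Sigma$ be a connected capillary hypersurface with nonempty boundary, properly embedded in a half-space of $\R^{n+1}$ at angle $\theta$. If $\Sigma$ has finite index and $H\neq0$, then $\Sigma$ is a spherical cap.
\end{theorem}

The main step is an a priori area bound for stable pieces of $\Sigma$ (Proposition \ref{prop:area}). Two sheets whose mean curvature vectors point towards each other cannot stay close over a large region. This principle is familiar for surfaces of bounded curvature (see e.g.\ \cite{RR}). We give an integral version of it that allows the sheets to fold and to end on the boundary.

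\subsection{Weakly stable capillary hypersurfaces in a half-space}
The case $H=0$ is the stable Bernstein problem for capillary hypersurfaces. Wang and Zhang \cite{WZ} solved it for embedded hypersurfaces with Euclidean area growth in three situations:
\begin{itemize}
\item for $n\le4$ and every angle;
\item for $n=5$ and $|\theta-90^\circ|<16.664^\circ$;
\item for $n=6$ and $|\theta-90^\circ|<4.580^\circ$.
\end{itemize}
Li, Lu and Xia \cite{LLX} removed the growth assumption for $n=3$ in a range of angles. For minimizers and small angles, Chodosh--Edelen--Li \cite{CEL} reduced the classification of cones to the one-phase Bernoulli problem, whose minimizing cones are now known to be flat for $n\le6$ \cite{OpenAI}. We prove the following.

\begin{theorem}\label{thm:bernstein}
There is $\varepsilon_0>0$ with the following property. Let $2\le n\le6$ and $\sin\theta\le\varepsilon_0$. Let $\Sigma$ be a connected capillary hypersurface with nonempty boundary, properly embedded in a half-space of $\R^{n+1}$ at angle $\theta$. If $\Sigma$ is weakly stable, then it is a half-hyperplane or a spherical cap.
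\end{theorem}

To our knowledge, for $n=5,6$ this is the first Bernstein theorem for stable capillary hypersurfaces at angles far from $\pi/2$, even if Euclidean area growth is assumed. The range $n\le 6$ is the natural one, since for $n=7$ there are singular minimizing cones for the Bernoulli problem \cite{DJ} and, at suitable angles, for the capillary problem \cite{FTW}.

Theorem \ref{thm:bernstein} does not settle the whole problem. The constant $\varepsilon_0$ comes from a compactness argument, and we do not treat minimal hypersurfaces at intermediate angles or hypersurfaces that are only immersed.

\subsection{Curvature estimates}
The minimal case of Theorem \ref{thm:bernstein} follows from a local estimate, which we state in Fermi coordinates. Let
\[U_r=\{(x,t)\in\R^n\times\R:\ |x|<r,\ 0\le t<r\}.\]
We consider smooth metrics on $U_4$ of the form
\begin{equation}\label{eq:metric}
g=dt^2+g_t,\qquad \|g-g_{eucl}\|_{C^4(U_4)}\le 1/100,
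\end{equation}
where the $g_t$ are metrics in the variable $x$. For a capillary hypersurface $\Sigma\subset U_4$ with second fundamental form $A$, we write $d(p)\in[0,\infty]$ for the intrinsic distance from $p$ to $\partial\Sigma=\Sigma\cap\{t=0\}$, and we set
\[\Lambda=|H|+\|\partial_tg\|_{C^3(U_4)}.\]

\begin{theorem}\label{thm:curv}
There are positive constants $\varepsilon_0,\delta,C$ with the following property. Let $2\le n\le6$ and let $g$ satisfy \eqref{eq:metric}. Let $\Sigma$ be a weakly stable capillary hypersurface properly embedded in $(U_4,g)$, with $\sin\theta\le\varepsilon_0$ and $\Lambda\le1$. Then
\begin{itemize}
\item $|A|\le C$ on $\Sigma\cap U_1$; and
\item $|A|\le C(\sin\theta+\Lambda)$ at the points of $\Sigma\cap U_1$ where $d\le\delta$.
\end{itemize}
\end{theorem}

In contrast with \cite{HS} and \cite{WZ}, the constant is independent of $\theta$. The order $\sin\theta$ cannot be improved (Remark \ref{rmk:sharp}). In a compact manifold we obtain:

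\begin{corollary}\label{cor:compact}
Let $M$ be a compact Riemannian manifold with boundary and $3\le\dim M\le7$. Every compact embedded weakly stable capillary hypersurface in $M$ with $\sin\theta\le\varepsilon_0$ satisfies $|A|\le C(M)(1+|H|)$.
\end{corollary}

The proof of Theorem \ref{thm:curv} rests on two recent classification theorems: that of Hong--Li--Wang \cite{HLW} for stable minimal hypersurfaces, and that of Long--Zhou \cite{LZ} for stable solutions of the Bernoulli problem. The idea of dividing the height by $\theta$ and blowing up to the Bernoulli problem is taken from \cite{CEL}; see also \cite{CFFS}. In \cite{CEL} the minimizing property is used to show that the hypersurface is a single graph of slope $O(\theta)$. Here we have neither that property nor an area bound. We obtain the graph from a barrier argument and a selection of scales (Propositions \ref{prop:slope} and \ref{prop:graph}).

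\subsection{Organization of the paper}
In section \ref{sec:prelim} we fix notation and state the two classification theorems. In section \ref{sec:index} we prove the area bound and Theorem \ref{thm:index}. In section \ref{sec:curv} we prove Theorem \ref{thm:curv} and deduce Theorem \ref{thm:bernstein} and Corollary \ref{cor:compact}.

\section{Preliminary}\label{sec:prelim}

Let $\nu$ be the unit normal of $\Sigma$, let $\eta$ be the outer conormal of $\partial\Sigma$, and let $N$ be the outer normal of $\partial M$. Our conventions are $A=\langle D_\cdot\nu,\cdot\rangle$, $H=\operatorname{tr}A$ and $\langle\nu,-N\rangle=\cos\theta$. Reversing $\nu$ changes $(H,\theta)$ into $(-H,\pi-\theta)$.

We will use the following standard fact. If $\Sigma$ is connected and properly embedded in a half-space or in $U_4$, then its complement has two components. We denote by $E$ the one out of which $\nu$ points.

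\subsection{Second variation}
The second variation is the quadratic form (see \cite{HS})
\[Q(\varphi)=\int_\Sigma|\nabla\varphi|^2-(|A|^2+\Ric(\nu,\nu))\varphi^2-\int_{\partial\Sigma}q\varphi^2,\]
where
\begin{equation}\label{eq:q}
q=\frac{h_{\partial M}(T,T)}{\sin\theta}+\cot\theta\,A(\eta,\eta).
\end{equation}
Here $h_{\partial M}$ is the second fundamental form of $\partial M$ and $T$ is a unit normal to $\partial\Sigma$ in $\partial M$. Test functions have compact support but need not vanish on $\partial\Sigma$.

Weak stability means that $Q(\varphi)\ge0$ whenever $\int_\Sigma\varphi=0$. Strong stability in an open set means that $Q(\varphi)\ge0$ for all $\varphi$ supported in that set. The index is the supremum of the dimensions of the spaces on which $Q$ is negative definite. A weakly stable hypersurface has index at most one. A hypersurface with finite index is strongly stable outside a compact set.

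On noncompact limits the volume constraint disappears (compare \cite{BB}).

\begin{lemma}\label{lem:weak}
Let $Q(\varphi)=\int|\nabla\varphi|^2-V\varphi^2-\int_{\partial}q\varphi^2$, with $V\ge0$, be a quadratic form on a manifold with possibly empty boundary. Suppose there is an infinite, locally finite family of disjoint interior balls carrying test functions $\chi_i$ with $\int\chi_i=1$ and $\sup_i\int|\nabla\chi_i|^2<\infty$. If $Q\ge0$ on test functions with zero integral, then $Q\ge0$ on all test functions.
\end{lemma}
\begin{proof}
Given $\varphi$, choose $k$ of the balls disjoint from its support. The function $\varphi-\frac1k(\int\varphi)\sum\chi_i$ has zero integral, so $0\le Q(\varphi)+C/k$. Let $k\to\infty$.
\end{proof}

\subsection{Identities in a half-space}
Let $M=\R^n\times[0,\infty)$, let $t$ be the last coordinate, and put $v=\langle\nu,\partial_t\rangle$. Then
\begin{equation}\label{eq:height}
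\Delta t=-Hv,\quad |\nabla t|^2=1-v^2\quad\text{on }\Sigma,\qquad \partial_\eta t=-\sin\theta\quad\text{on }\partial\Sigma.
\end{equation}
As in \cite{HS}, we use the function $w=1-v\cos\theta$. Since $\Delta v=-|A|^2v$ and $\partial_\eta v=-\sin\theta\,A(\eta,\eta)$, it satisfies $\Delta w+|A|^2w=|A|^2$ and $\partial_\eta w=qw$. Therefore
\[Q(w\varphi)=\int_\Sigma w^2|\nabla\varphi|^2-w|A|^2\varphi^2.\]
If $\varphi$ is supported in a set where $\Sigma$ is strongly stable, we get
\begin{equation}\label{eq:stab}
\int_\Sigma|A|^2\varphi^2\le\frac{4}{1-|\cos\theta|}\int_\Sigma|\nabla\varphi|^2.
\end{equation}

\subsection{Two classification theorems}
The following results are used only in section \ref{sec:curv}.

\begin{theorem}[{\cite[Corollary 1.2]{HLW}}]\label{thm:HLW}
For $2\le n\le6$, a complete connected two-sided stable minimal immersion of an $n$-manifold without boundary into $\R^{n+1}$ is flat.
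\end{theorem}

The cases $n=3,4,5$ are due to Chodosh--Li \cite{CL}, Chodosh--Li--Minter--Stryker \cite{CLMS} and Mazet \cite{Mazet}.

\begin{theorem}[\cite{LZ}]\label{thm:LZ}
Let $2\le n\le6$, and let $\Omega\subset\R^n$ be a closed domain with smooth boundary and outer normal $\eta$. Let $u\in C^\infty(\Omega)$ be positive and harmonic in the interior, with $u=0$ and $|Du|=1$ on $\partial\Omega$. Put $\kappa=-D^2u(\eta,\eta)$, the mean curvature of the free boundary, and assume that
\begin{equation}\label{eq:bernoulli}
\int_{\partial\Omega}\kappa\varphi^2\le\int_\Omega|D\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\R^n).
\end{equation}
Then $D^2u\equiv0$.
\end{theorem}

The case $n=6$ implies the others by adding variables. The cases $n=3$ and $n=4$ were proved earlier in \cite{CFFS} and \cite{FS}.

\section{The structure of capillary hypersurfaces with finite index}\label{sec:index}

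In this section $\Sigma$ is connected and properly embedded in $\R^n\times[0,\infty)$, and $\nu$ is chosen so that $H>0$. We write $B_r(x)$ for the intersection of a Euclidean ball with the half-space, and $a(x,r)$ for the area of $\Sigma\cap B_r(x)$.

\subsection{An area bound}
Fix a unit vector $e$. Let $\zeta:\Sigma\to[0,1]$ be a Lipschitz function with compact support in
\[\Sigma_e=\{p\in\Sigma\setminus\partial\Sigma:\ \langle\nu(p),e\rangle\ne0\}.\]
For $y\in e^\perp$, let $\ell_y$ be the line through $y$ with direction $e$. A \emph{gap} of $\ell_y$ is a pair of consecutive points $p$ and $p'=p+\rho e$ of $\ell_y\cap\Sigma$, with $\rho>0$, such that
\[\langle\nu(p),e\rangle<0<\langle\nu(p'),e\rangle,\qquad \zeta(p)=\zeta(p')=1.\]
We call $\rho$ the width of the gap.

\begin{lemma}\label{lem:gaps}
We have
\[\int_{e^\perp}\ \sum_{\text{gaps of }\ell_y}\frac1\rho\ dy\le\frac3H\int_\Sigma\frac{|\nabla\zeta|^2}{|\langle\nu,e\rangle|}.\]
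\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of all pairs $(p,p')\in\Sigma_e\times\Sigma_e$, consecutive or not, such that $p'=p+\rho e$ with $\rho>0$ and $\langle\nu(p),e\rangle<0<\langle\nu(p'),e\rangle$. This is an $n$-manifold, and its projection to $e^\perp$ is a local diffeomorphism. We give it the flat metric pulled back from $e^\perp$.

Locally, $p$ and $p'$ move on graphs $f_-<f_+$ over $e^\perp$, and $\rho=f_+-f_-$. By the mean curvature equation, the vector field
\[X=\frac{Df_+}{\sqrt{1+|Df_+|^2}}-\frac{Df_-}{\sqrt{1+|Df_-|^2}}\]
satisfies $\dv X=-2H$. The Hessian of $\xi\mapsto\sqrt{1+|\xi|^2}$ lies between $0$ and the identity, so $X\cdot D\rho\ge|X|^2$. Hence every Lipschitz function $\psi$ with compact support in $\mathcal P$ satisfies
\begin{equation}\label{eq:pairs}
2H\int_{\mathcal P}\frac{\psi^2}{\rho}
=\int_{\mathcal P}\Big(2\frac{\psi}{\rho}X\cdot D\psi-\frac{\psi^2}{\rho^2}X\cdot D\rho\Big)
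\le\int_{\mathcal P}|D\psi|^2.
\end{equation}

We cannot simply restrict to consecutive pairs, since a fold of $\Sigma$ may appear between them. Instead we take
\[\psi(p,p')=\Big(\min\{\zeta(p),\zeta(p')\}-\max_{o}\zeta(o)\Big)_+,\]
where $o$ ranges over the points of $\Sigma$ strictly between $p$ and $p'$. The maximum is zero if there are none. This function equals $1$ on gaps.

Over a small ball of $e^\perp$, the support of $\zeta$ is covered by finitely many disjoint graphs. Thus $\psi$ is locally Lipschitz. Its support is compact: both points lie in the support of $\zeta$, and they cannot merge because $\Sigma$ is embedded and $\langle\nu,e\rangle$ has opposite signs at them.

Fix a generic $y$ and a pair on $\ell_y$ with $\psi>0$. Then $D\psi=D\zeta(p_*)-D\zeta(o_*)$. Here $p_*$ is an endpoint realizing the minimum, $o_*$ is a point realizing the maximum, and the second term is absent if the maximum is zero. The other endpoint is the nearest point to $p_*$, on its side, where $\zeta\ge\zeta(p_*)$. So a given point is $p_*$ for at most two pairs. Similarly, the endpoints are the nearest points on the two sides of $o_*$ where $\zeta>\zeta(o_*)$. So a given point is $o_*$ for at most one pair. Since $D\psi=0$ almost everywhere on $\{\psi=0\}$, we obtain
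\[\int_{\mathcal P}|D\psi|^2\le6\int_{e^\perp}\sum_{p\in\ell_y\cap\Sigma_e}|D\zeta(p)|^2\,dy\le6\int_\Sigma\frac{|\nabla\zeta|^2}{|\langle\nu,e\rangle|}.\]
In the last step we used $|D\zeta|\le|\nabla\zeta|/|\langle\nu,e\rangle|$ and $dy=|\langle\nu,e\rangle|\,dA$. The lemma now follows from \eqref{eq:pairs}.
\end{proof}

\begin{proposition}\label{prop:area}
If $\Sigma$ is strongly stable in $B_R(x_0)$ and $HR\le1$, then
\[a(x_0,R/2)\le C(n,\theta)\frac{R^{n-1}}{H}.\]
\end{proposition}
\begin{proof}
We first prove an estimate with a small error term.

\begin{claim}
For every $\epsilon>0$ there is $C_\epsilon=C(n,\theta,\epsilon)$ such that, whenever $B_{4r}(x)\subset B_R(x_0)$ and $r\le R$,
\begin{equation}\label{eq:absorb}
a(x,r)\le\epsilon\,a(x,4r)+C_\epsilon\,r^{n-1}/H.
\end{equation}
\end{claim}

By scaling we take $r=1$ and $H\le1$, and we drop $x$ from the notation. Let $\chi$ be a cutoff function that equals $1$ on $B_1$ and is supported in $B_2$. Let $\lambda(s)=\min\{1,(2s-1)_+\}$ and $\sigma=(1-|\cos\theta|)/2$. For a unit vector $e$, put
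\[\zeta=\chi\cdot\lambda\Big(\frac{|\langle\nu,e\rangle|}{\epsilon}\Big)\cdot\lambda\Big(\frac t\epsilon+\frac{|v-\cos\theta|}{\sigma}\Big).\]
The last factor vanishes near $\partial\Sigma$, so $\zeta$ has compact support in $\Sigma_e$. On this support $|\langle\nu,e\rangle|\ge\epsilon/2$ and $|\nabla\zeta|\le C_\epsilon(1+|A|)$. By \eqref{eq:stab},
\begin{equation}\label{eq:zeta}
\int_\Sigma\frac{|\nabla\zeta|^2}{|\langle\nu,e\rangle|}\le C_\epsilon\,a(4).
\end{equation}

At a point of $\Sigma\cap B_1$ where $\zeta<1$, either $|\langle\nu,e\rangle|<\epsilon$, or else $t<\epsilon$ and $1-v^2\ge\sigma$. Integrating by parts with \eqref{eq:height}, we find
\[\int_{\Sigma\cap\{t<\epsilon\}}\chi^2(1-v^2)=\int_\Sigma\min\{t,\epsilon\}\big(\chi^2Hv-2\chi\langle\nabla\chi,\nabla t\rangle\big)\le C\epsilon\,a(2).\]
There is no boundary term, because $t=0$ on $\partial\Sigma$. It follows that
\begin{equation}\label{eq:bad}
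\int_{\Sigma\cap B_1\cap\{\zeta<1\}}|\langle\nu,e\rangle|\le C(n,\theta)\,\epsilon\,a(2).
\end{equation}

Almost every line $\ell_y$ misses $\partial\Sigma$ and is transverse to $\Sigma$. For such a line, let $k(y)$ be the number of points of $\ell_y\cap\Sigma\cap B_1$. Let $b(y)$ be the number of those points where $\zeta<1$, and let $m(y)$ be the number of gaps contained in $B_1$. Since $\Sigma$ bounds $E$, the sign of $\langle\nu,e\rangle$ alternates along the line. Therefore
\[k\le2m+2b+2.\]
The widths of these $m$ gaps add up to at most $2$, so $m^2\le2\sum1/\rho$ by the Cauchy--Schwarz inequality. We integrate over the projection of $B_1$ and use Lemma \ref{lem:gaps}, \eqref{eq:zeta} and \eqref{eq:bad}. This gives
\[\int_{\Sigma\cap B_1}|\langle\nu,e\rangle|=\int k\,dy\le C_\epsilon\big(a(4)/H\big)^{1/2}+C\epsilon\,a(4)+C.\]
Sum this over an orthonormal basis of vectors $e$, for which $\sum|\langle\nu,e\rangle|\ge1$, and apply Young's inequality. After renaming $\epsilon$, we obtain the claim.

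We finish with Simon's absorption argument \cite{Simon}. Let $S$ be the supremum of $r^{1-n}a(x,r)$ over all $x$ in the half-space and $r\le R$ with $B_{2r}(x)\subset B_R(x_0)$. It is finite, since $\Sigma$ is smooth and proper. Such a ball $B_r(x)$ is covered by $C(n)$ balls $B_{r/8}(x_i)$ with centers in $B_r(x)$. The balls $B_{r/2}(x_i)$ are admissible in the definition of $S$. Hence \eqref{eq:absorb} yields $S\le C(n)(\epsilon S+C_\epsilon/H)$. Choosing $\epsilon$ small proves the proposition.
\end{proof}

\subsection{Hypersurfaces with nonzero mean curvature}

\begin{customthm}{\ref{thm:index}}
A connected capillary hypersurface with nonempty boundary, finite index and $H\ne0$, properly embedded in a half-space of $\R^{n+1}$, is a spherical cap.
\end{customthm}
\begin{proof}
The hypersurface is strongly stable outside a compact set $K$. By Proposition \ref{prop:area}, its area is uniformly bounded in the balls of radius $1/(2H)$ that are far from $K$. Thus $a(0,R)\le CR^{n+1}$ for large $R$.

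Let $\chi$ be a cutoff function that vanishes near $K$ and equals $1$ outside a larger compact set. The polynomial growth allows us to use $\varphi=\chi e^{-\epsilon|x|}$ in \eqref{eq:stab}. Since $|A|^2\ge H^2/n$, we get
\[\frac{H^2}{n}\int_\Sigma\varphi^2\le C\int_\Sigma|\nabla\chi|^2+C\epsilon^2\int_\Sigma\varphi^2.\]
Letting $\epsilon\to0$ shows that $\Sigma$ has finite area.

For $\varphi\ge0$ with compact support, \eqref{eq:height} gives $\sin\theta\int_{\partial\Sigma}\varphi\le\int_\Sigma|\nabla\varphi|+H\varphi$. So the boundary term in the Michael--Simon inequality \cite{MS} can be absorbed, and
\[\|\varphi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma|\nabla\varphi|+H\varphi.\]
For $x\in\Sigma$, the function $a(r)=a(x,r)$ therefore satisfies $a^{(n-1)/n}\le C(a'+Ha)$ for almost every $r$. Integrating, we obtain $a(x,1)\ge c>0$, with $c$ independent of $x$.

Since $\Sigma$ is proper and has finite area, it is compact. A compact embedded capillary hypersurface in a half-space is a spherical cap, by Alexandrov reflection \cite{Wente}.
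\end{proof}

\section{Curvature bounds for capillary hypersurfaces}\label{sec:curv}

Throughout this section $2\le n\le6$, the metric satisfies \eqref{eq:metric}, and $\Sigma\subset U_4$ is properly embedded and weakly stable with $\Lambda\le1$. By considering each component separately, we assume that $\Sigma$ is connected. We choose $\nu$ so that $\theta\le\pi/2$. Constants depend only on $n$.

We write $\D_r(p)$ for intrinsic balls, $v=\langle\nu,\partial_t\rangle$, and $\pi(x,t)=x$. Since $D^2t=\frac12\partial_tg$, we have $|\Delta t|\le C\Lambda$ on $\Sigma$.

Suppose a piece of $\Sigma$ is a graph $t=f(x)$ with $|Df|\le1$. Its second fundamental form with respect to the upward normal satisfies
\begin{equation}\label{eq:A}
\sqrt{1+|Df|_g^2}\;A_{ij}=-f_{ij}+\Gamma_{ij}^kf_k+S_{ij},
\end{equation}
where $\Gamma^k_{ij}$ are the Christoffel symbols of $g_t$ at $t=f$, and
\[S_{ij}=\tfrac12\partial_tg_{ij}+\tfrac12g^{kl}f_k(f_i\partial_tg_{jl}+f_j\partial_tg_{il}).\]
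Taking the trace with the induced metric $\gamma$ gives
\begin{equation}\label{eq:pde}
\mathcal Lf:=\gamma^{ij}(f_{ij}-\Gamma^k_{ij}f_k)=b(x,f,Df),\qquad\|b\|_{C^1}\le C\Lambda.
\end{equation}

\subsection{Interior estimates}

\begin{lemma}\label{lem:interior}
Let $0<s\le\min\{d(p),1\}$, and assume that $\D_s(p)$ has compact closure in $\Sigma$. Then $|A|(p)\le C/s$. Moreover, there is $c>0$ such that
\begin{equation}\label{eq:harnack}
t+s|\nabla t|+s^2|A|\le C\big(t(p)+\Lambda s^2\big)\qquad\text{on }\D_{cs}(p).
\end{equation}
\end{lemma}
\begin{proof}
Suppose the first estimate fails. The usual point-picking and rescaling (see e.g.\ \cite{RST}) then produce a complete two-sided minimal immersion into $\R^{n+1}$, without boundary, with $|A|\le2$ everywhere and $|A|=1$ at one point. We take the limit in the pointed sense, so that its compact subsets embed in the approximating hypersurfaces. Hence it is weakly stable. It is noncompact and has bounded geometry, so it is strongly stable by Lemma \ref{lem:weak}. This contradicts Theorem \ref{thm:HLW}.

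Thus $|A|\le C/s$ on $\D_{s/2}(p)$. In particular, at scale $s$ the induced metric near $p$ is uniformly Lipschitz in graphical coordinates. Since $t>0$ and $|\Delta t|\le C\Lambda$, the Harnack inequality and the interior gradient estimate bound the first two terms in \eqref{eq:harnack}.

Let $\mu=t(p)/s+\Lambda s$. If $\mu$ is larger than a small constant, the bound on the third term follows from $|A|\le C/s$. Otherwise $\Sigma$ is a graph near $p$ at scale $s$, with $|f|\le C\mu s$ and $|Df|\le C\mu\le1$. The Schauder estimates for \eqref{eq:pde} give $|D^2f|\le C\mu/s$ on a smaller ball, and we conclude by \eqref{eq:A}.
\end{proof}

We can iterate \eqref{eq:harnack} along a curve of length at most $Cs$ on which $d\ge s/C$. This shows that the values of $t+\Lambda s^2$ at the two endpoints are comparable. We refer to this as the Harnack chain.

\subsection{The slope near the boundary}
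We first show that a slope which is small in a fixed sense is in fact of order $\theta$.

\begin{lemma}\label{lem:barrier}
Let $p\in\Sigma\cap U_3$ with $0<s=d(p)\le1/10$. If $|\nabla t|\le1/10$ on $\D_{2s}(p)$, then
\[t(p)\le C(\theta+\Lambda s)s.\]
\end{lemma}
\begin{proof}
Translate so that $\pi(p)=0$. Let $B_r\subset\R^n$ be the largest ball centered at $0$ that carries a positive function $f$ whose graph passes through $p$ and lies in $\D_{2s}(p)$. On $\D_{2s}(p)$ the map $\pi$ changes lengths by less than two percent.

A shortest path from $p$ to $\partial\Sigma$ cannot remain on the graph, so $r\le1.1s$. The graph therefore stays away from $\partial\D_{2s}(p)\setminus\partial\Sigma$. By maximality, its closure meets $\partial\Sigma$ at a point above some $y\in\partial B_r$. In particular $r\ge0.9s$. We have $f(y)=0$ and $|Df(y)|\le C\theta$.

Let $m=\min_{\overline B_{r/2}}f$. Over $B_{r/2}$ we have $d\ge s/3$, so the Harnack chain gives $t(p)\le C(m+\Lambda s^2)$. For a large constant $k$, Hopf's barrier
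\[\beta=e^{-k|x|^2/r^2}-e^{-k}\]
satisfies $\mathcal L\beta\ge c/r^2$ on $B_r\setminus B_{r/2}$.

If $m\ge C\Lambda r^2$ with $C$ large, then $\mathcal L(f-m\beta)\le0$ on this annulus and $f\ge m\beta$ on its boundary. The maximum principle gives $f\ge m\beta$ in the annulus. Comparing derivatives at $y$, we get $m\le C\theta r$. In either case $m\le C(\theta+\Lambda s)s$.
\end{proof}

The next proposition removes the hypothesis on the slope. Its proof does not use embeddedness.

\begin{proposition}\label{prop:slope}
There are $\theta_0,\delta_0>0$ such that, if $\theta\le\theta_0$, then at every point of $\Sigma\cap U_2$ with $0<d\le\delta_0$ we have
\[v>0,\qquad|\nabla t|\le C(\theta+\Lambda d),\qquad|A|\le C(\theta/d+\Lambda).\]
\end{proposition}
\begin{proof}
By \eqref{eq:harnack}, there is a small $\sigma>0$ such that $|\nabla t|\le1/10$ at all points of $\Sigma\cap U_3$ where $0<d\le\sigma$ and $t\le\sigma d$. Call a point \emph{high} if $t>\sigma d$. We take $\theta_0<\sigma$. Then every compact subset of $\partial\Sigma$ has a neighborhood without high points, because $|\nabla t|=\sin\theta$ on $\partial\Sigma$.

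Suppose there is a high point $p\in U_{5/2}$ with $d(p)\le3\delta_0$. If $\D_{2d(p)}(p)$ contains a high point $p'$ with $d(p')\le d(p)/2$, we replace $p$ by $p'$ and repeat. The total displacement is at most $12\delta_0$, so the points stay in a compact subset of $\Sigma\cap U_3$. Since $d$ is halved at each step, the process stops. We obtain a high point $p$, with $s=d(p)\le3\delta_0$, such that $\D_{2s}(p)$ contains no high point with $d\le s/2$.

Let $\tilde p$ be the point with $d(\tilde p)=s/8$ on a shortest path from $p$ to $\partial\Sigma$. The ball $\D_{s/4}(\tilde p)$ lies in $\D_{2s}(p)$, and $d\le3s/8$ on it. Hence it contains no high point, and $|\nabla t|\le1/10$ on it. We apply Lemma \ref{lem:barrier} at $\tilde p$ and then the Harnack chain along the path. This gives
\[\sigma s<t(p)\le C(\theta+\Lambda s)s\le C(\theta_0+3\delta_0)s,\]
which is false if $\theta_0$ and $\delta_0$ are small.

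So there are no such high points, and Lemma \ref{lem:barrier} applies at every point of $\Sigma\cap U_2$ with $0<d\le\delta_0$. The two estimates follow from \eqref{eq:harnack}. Finally, $v$ does not vanish along a shortest path to $\partial\Sigma$, and it equals $\cos\theta>0$ at the end of that path.
\end{proof}

\begin{proposition}\label{prop:graph}
There is $\delta_1\in(0,\delta_0)$ such that, if $\theta\le\theta_0$ and $p\in\partial\Sigma\cap U_{3/2}$, then $\pi$ is injective on $\D_{\delta_1}(p)$.
\end{proposition}
\begin{proof}
Suppose that $y,z\in\D_{\delta_1}(p)$ lie on the same vertical line, with $z$ above $y$. We have $v>0$ at both points. So the points just above $y$ are outside $E$, and the points just below $z$ are in $E$. Let $o$ be the infimum of the points of $E$ on the segment from $y$ to $z$. Then $o\in\Sigma$ lies strictly between $y$ and $z$, and $v(o)\le0$.

Proposition \ref{prop:slope} now shows that $d(o)>\delta_0$. On the other hand, $t(o)<\delta_1$. We apply \eqref{eq:harnack} at $o$ with a radius $s\le\delta_0$, and get $|\nabla t|\le C(\delta_1/s+s)$ on $\D_{cs}(o)$. Choose first $s$ small and then $\delta_1$ much smaller. Then $\Sigma$ contains the graph $G$ of a positive function $f$ that passes through $o$ and is defined on the ball of radius $4\delta_1$ around $\pi(o)$.

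Join $z$ to $p$ in $\Sigma$ by a path of length less than $\delta_1$. The function $t-f\circ\pi$ is positive at $z$ and negative at $p$, so the path meets $G$. Since $\Sigma$ is embedded, the set of times at which the path lies in $G$ is open as well as closed. Thus the whole path lies in $G$, which is impossible because $t(p)=0$.
\end{proof}

\subsection{The curvature estimate}

\begin{customthm}{\ref{thm:curv}}
There are $\varepsilon_0,\delta,C>0$ such that, if $\sin\theta\le\varepsilon_0$, then $|A|\le C$ on $\Sigma\cap U_1$, and $|A|\le C(\sin\theta+\Lambda)$ on $\Sigma\cap U_1\cap\{d\le\delta\}$.
\end{customthm}
\begin{proof}
Take $\delta=\delta_0$. By Lemma \ref{lem:interior}, it is enough to prove the second estimate. If it fails for all $\varepsilon_0$ and $C$, then there are metrics $g_j$, hypersurfaces $\Sigma_j$ with angles $\theta_j\to0$, and points $q_j\in\Sigma_j\cap U_1$ such that
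\[d(q_j)\le\delta_0,\qquad|A|(q_j)\ge j^2(\theta_j+\Lambda_j).\]
Proposition \ref{prop:slope} implies that $d(q_j)\to0$.

\medskip
\noindent\emph{Step 1: the blow-up.}
To a point $q$ we attach the length $r(q)=\theta_j/|A|(q)$. Starting from $q_j$, we move from $q$ to a point of $\D_{jr(q)}(q)$ where $|A|>2|A|(q)$, as long as such a point exists. The total displacement is at most $2/j$, so the process stops at some point $p_j$. With $r_j=r(p_j)$, we have
\begin{equation}\label{eq:scale}
r_j\le j^{-2},\qquad \Lambda_jr_j/\theta_j\le j^{-2},\qquad|A|\le2\theta_j/r_j\ \text{ on }\D_{jr_j}(p_j).
\end{equation}
Proposition \ref{prop:slope} gives $d(p_j)\le Cr_j$. Let $o_j\in\partial\Sigma_j$ be a nearest point to $p_j$. After an affine change of the variable $x$, we may assume that $o_j=0$ and that $g_j$ is Euclidean at $0$.

By Proposition \ref{prop:graph}, for large $j$ the ball $\D_{jr_j/2}(o_j)$ is the graph of a function $f_j$. Define
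\[u_j(x)=\frac{f_j(r_jx)}{\theta_jr_j}\qquad\text{on }\Omega_j=r_j^{-1}\pi\big(\D_{jr_j/2}(o_j)\big).\]
On this ball $\Lambda_jd\le\theta_j$, so $|Du_j|\le C$ by Proposition \ref{prop:slope}. From \eqref{eq:A} and \eqref{eq:scale} we get
\begin{equation}\label{eq:hess}
D^2u_j=-\frac{r_j}{\theta_j}A+o(1).
\end{equation}
Hence $|D^2u_j|\le C$, and $|D^2u_j|\to1$ at the point corresponding to $p_j$. Equation \eqref{eq:pde} becomes a quasilinear equation for $u_j$ that converges to $\Delta u=0$. On the part of $\partial\Omega_j$ coming from $\partial\Sigma_j$ we have $u_j=0$ and $|Du_j|_{g_j}=\tan\theta_j/\theta_j\to1$.

Within a fixed intrinsic distance of this boundary $|Du_j|\ge1/2$, so we can use $u_j$ as a coordinate. This is the partial hodograph transform of \cite{KN}. The new unknown is bounded in $C^{1,1}$. It solves a uniformly elliptic quasilinear equation in a half-ball of fixed size, with a uniformly oblique boundary condition. We differentiate in the tangential directions and apply the $W^{2,p}$ estimates of \cite{ADN}. Together with the equation, this gives uniform $C^{2,\alpha}$ bounds for $u_j$ and for the boundary. The interior bounds follow from the Schauder estimates.

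We may therefore pass to a pointed limit in $C^2$. It consists of a complete connected flat manifold $\Omega$ with nonempty boundary, a local isometry $\iota:\Omega\to\R^n$, and a function $u$ with bounded gradient and Hessian such that
\begin{equation}\label{eq:limit}
u>0,\ \ \Delta u=0\ \text{ in the interior},\qquad u=0,\ \ |Du|=1\ \text{ on }\partial\Omega.
\end{equation}
The limit is smooth by \cite{KN}, and $D^2u\not\equiv0$. The map $\iota$ is injective on the interior, because each $\Omega_j$ is a subset of $\R^n$.

\medskip
\noindent\emph{Step 2: $\kappa=-D^2u(\eta,\eta)$ is positive.}
The function $P=|Du|^2$ satisfies $\Delta P=2|D^2u|^2$. We claim that $P\le1$. Otherwise $\sup(P-\epsilon u)>1$ for some $\epsilon>0$. Along a maximizing sequence, $u$ is bounded and $P>1$. The gradient estimate $|Du|\le Cu/\operatorname{dist}(\cdot,\partial\Omega)$ shows that the sequence stays at bounded distance from $\partial\Omega$.

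Taking a pointed limit as in Step 1, we find another solution of \eqref{eq:limit} with nonempty boundary. On it, the subharmonic function $P-\epsilon u$ attains a maximum greater than $1$, although it equals $1$ on the boundary. This contradicts the strong maximum principle.

So $P\le1$, and $P$ is not constant since $D^2u\not\equiv0$. As $Du=-\eta$ on $\partial\Omega$, Hopf's lemma gives $2\kappa=\partial_\eta P>0$. We also note that $\Delta u=0$ implies $\dv_{\partial\Omega}\eta=-\kappa$.

\medskip
\noindent\emph{Step 3: $\iota$ is a proper embedding.}
Suppose two distinct points have the same image. Since $\iota$ is injective on the interior, both are boundary points, and their outer normals are opposite. In suitable coordinates, their neighborhoods map to $\{x_n\ge\phi_1(x')\}$ and $\{x_n\le\phi_2(x')\}$. Here $\phi_1\ge\phi_2$, and both functions vanish at $0$ together with their gradients. Step 2 gives $\Delta\phi_1(0)<0<\Delta\phi_2(0)$. This is impossible at a minimum of $\phi_1-\phi_2$, so $\iota$ is injective.

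By the bound on the Hessian, there is $c>0$ such that every point of $\Omega$ is within distance $1$ of the center of an interior ball of radius $c$. Disjoint balls have disjoint images, and only finitely many of these fit in a bounded subset of $\R^n$. Hence $\iota$ is proper. We may thus regard $\Omega$ as a closed domain of $\R^n$ with smooth boundary. It is noncompact, by the maximum principle applied to $u$.

\medskip
\noindent\emph{Step 4: $u$ is stable.}
By \eqref{eq:scale} we have $r_j^2(|A|^2+\Ric(\nu,\nu))\to0$. Since $|h_{\partial M}|\le C\Lambda_j$, the relations \eqref{eq:q}, \eqref{eq:scale} and \eqref{eq:hess} show that $r_jq\to\kappa$.

Let $\varphi$ be a test function on $\Omega$ with zero integral. We transplant it to $\Sigma_j$ and restore the zero integral by adding a multiple of a fixed bump function, with coefficient tending to zero. Weak stability then gives \eqref{eq:bernoulli} for $\varphi$ in the limit. The interior balls of Step 3 allow us to apply Lemma \ref{lem:weak}, so \eqref{eq:bernoulli} holds for all test functions.

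Theorem \ref{thm:LZ} now gives $D^2u\equiv0$, a contradiction.
\end{proof}

\begin{remark}\label{rmk:sharp}
Scale an $n$-dimensional catenoid with vertical axis so that its upper end has slope $\tan\theta$ over the unit sphere, and keep the part outside that sphere. After a vertical translation, this is a minimal capillary graph with $|A|=\sqrt{n(n-1)}\sin\theta$ on the boundary. Its slope, its curvature and the function $q$ are bounded independently of small $\theta$. By the trace and Poincar\'e inequalities, it is strongly stable in balls of a radius that depends only on $n$. So the factor $\sin\theta$ in Theorem \ref{thm:curv} cannot be replaced by $o(\sin\theta)$.
\end{remark}

\subsection{Weakly stable hypersurfaces in a half-space}

\begin{customthm}{\ref{thm:bernstein}}
Let $2\le n\le6$ and $\sin\theta\le\varepsilon_0$. A connected weakly stable capillary hypersurface with nonempty boundary, properly embedded in a half-space of $\R^{n+1}$, is a half-hyperplane or a spherical cap.
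\end{customthm}
\begin{proof}
If $H\ne0$, apply Theorem \ref{thm:index}. If $H=0$, fix $p\in\Sigma$ and apply Theorem \ref{thm:curv} to $(R^{-1}\Sigma)\cap U_4$, for which $\Lambda=0$. This gives $|A|(p)\le C/R$ for all large $R$. Hence $A\equiv0$, and $\Sigma$ is a half-hyperplane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Multiply lengths in $M$ by $K(1+|H|)$, where $K$ is large and depends only on $M$. Then Fermi coordinates around each point of $\partial M$ satisfy \eqref{eq:metric}, and $\Lambda\le1$. Theorem \ref{thm:curv} bounds $|A|$ at the points within distance $1$ of $\partial M$. At the other points we use the first estimate of Lemma \ref{lem:interior}, whose proof applies equally in normal coordinates. Scaling back gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I}, Comm. Pure Appl. Math. 12 (1959).

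\bibitem{BB} L. Barbosa and P. B\'erard, \emph{Eigenvalue and ``twisted'' eigenvalue problems, applications to CMC surfaces}, J. Math. Pures Appl. 79 (2000).

\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli and J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, preprint (2025).

\bibitem{CEL} O. Chodosh, N. Edelen and C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, Ars Inven. Anal. (2025), Paper No. 2.

\bibitem{CL} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024).

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{DD} L. De Masi and G. De Philippis, \emph{Min-max construction of minimal surfaces with a fixed angle at the boundary}, preprint (2021).

\bibitem{DJ} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

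\bibitem{FS} X. Fern\'andez-Real and J. Serra, \emph{The stability conjecture for the Bernoulli problem in dimension four}, arXiv:2609.05669.

\bibitem{FTW} B. Firester, R. Tsiamis and Y. Wang, \emph{Area-minimizing capillary cones}, arXiv:2601.18794.

\bibitem{HLW} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{HS} H. Hong and A. B. Saturnino, \emph{Capillary surfaces: stability, index and curvature estimates}, J. Reine Angew. Math. 803 (2023).

\bibitem{INS} S. Ilias, B. Nelli and M. Soret, \emph{On the entropies of hypersurfaces with bounded mean curvature}, Math. Ann. 364 (2016).

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

\bibitem{LZZ} C. Li, X. Zhou and J. J. Zhu, \emph{Min-max theory for capillary surfaces}, J. Reine Angew. Math. 818 (2025).

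\bibitem{LLX} J. Li, C. Lu and C. Xia, \emph{Stable capillary minimal hypersurfaces in $\R^4_+$}, arXiv:2609.24251.

\bibitem{LZ} Z. Long and J. Zhou, \emph{Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, arXiv:2611.22799.

\bibitem{Mazet} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{Niu} G. Niu, \emph{On do Carmo's question: the properly embedded case}, arXiv:2611.08454.

\bibitem{OpenAI} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\bibitem{RR} A. Ros and H. Rosenberg, \emph{Properly embedded surfaces with constant mean curvature}, Amer. J. Math. 132 (2010).

\bibitem{RST} H. Rosenberg, R. Souam and E. Toubiana, \emph{General curvature estimates for stable $H$-surfaces in 3-manifolds and applications}, J. Differential Geom. 84 (2010).

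\bibitem{Simon} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem{WZ} G. Wang and X. Zhang, \emph{Regularity of stable capillary minimal hypersurfaces}, arXiv:2605.20964.

\bibitem{Wente} H. C. Wente, \emph{The symmetry of sessile and pendent drops}, Pacific J. Math. 88 (1980).

\end{thebibliography}
\end{document}
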